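\documentclass[10pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Wh}{\mathrm{Wh}}

\title{Symplectic disjunction and stable Morse theory.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
If a closed manifold $M$ fibers over the circle, a symplectic isotopy of $T^*M$ moves the zero section off itself. Whether the converse holds is a problem raised by Sikorav in 1986. We show that it fails in every dimension at least $5$, and we solve the disjunction problem completely in dimension at least $6$: the only obstructions are the Novikov homology and its torsion. Thus symplectic disjunction obeys stable Morse theory, and ignores the obstruction to fibering that comes from the relations of the fundamental group. The same method proves a Lagrangian $s$-cobordism theorem in dimension $5$, where the smooth theorem is false.
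\end{abstract}

\tableofcontents

\section{Introduction}

The graph of a closed $1$-form on a manifold $M$ is a Lagrangian submanifold of $T^*M$, which meets the zero section $0_M$ at the zeros of the form. A good part of symplectic topology grew from the expectation that the zeros forced by Morse theory persist when this graph is moved by a Hamiltonian isotopy and ceases to be a graph. The most basic form of the question is whether any intersection point has to persist at all.

Let $M$ be closed and connected. Call a class $u\in H^1(M;\R)$ \emph{displacing} if there is a symplectic isotopy $(\phi_t)$ of $T^*M$, starting at the identity and of flux $u$, with $\phi_1(0_M)\cap 0_M=\varnothing$. The class of a nowhere vanishing closed form is displacing, as translation by this form shows. Such a form exists if and only if $M$ fibers over the circle.

\medskip
\noindent\textbf{Sikorav's disjunction problem} \cite{Si1}. \emph{If $M$ has a displacing class, does it fiber over the circle?}
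\medskip

Sikorav gave positive answers under additional hypotheses, and proved that the Novikov homology of a displacing class vanishes \cite{Si1,Si3}. On the topological side, the theorems of Farrell \cite{Fa} and Latour \cite{Lat} say that in dimension at least $6$ there are exactly three obstructions to representing $u\neq0$ by a nowhere vanishing closed form. The first two are the Novikov homology and a Whitehead torsion. The third concerns the fundamental group: for an integral class, the kernel of $u:\pi_1(M)\to\Z$ has to be finitely presented. Using the groups of Bestvina and Brady \cite{BeBr}, Damian showed that it is independent of the other two \cite{Da1}.

In high dimension, the problem is therefore to decide whether symplectic topology detects the relations of the fundamental group. Barraud obtained generators of this group from Floer theory \cite{Ba}, a Novikov version of the group was built in \cite{BGGL}, and Barraud and Bertuol recovered both generators and relations from a stable Morse function \cite{BaBe}. As they point out, their relations give no numerical constraint. For exact forms, it is known that stabilization can lower the number of critical points \cite{Da2}, and a Hamiltonian diffeomorphism with fewer nondegenerate fixed points than the Morse number was found recently in dimension $12$ \cite{Op}. These results lower a positive count, and do not decide when the count can be zero.

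\medskip

Our main result determines the displacing classes. The algebraic terms are recalled in section \ref{sec:novikov}.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected manifold of dimension $n\geq6$, and let $u\in H^1(M;\R)$ be nonzero. The following are equivalent.
\begin{enumerate}
\item The class $u$ is displacing.
\item The class $u$ is stably nonsingular: there are a closed form $\alpha$ in the class $u$ and a function $S$ on some $M\times\R^N$, equal to a nondegenerate quadratic form on $\R^N$ outside a compact set, such that $\alpha+dS$ has no zero.
\item The Novikov homology $H_*(M;\Lambda_u)$ and the torsion $\tau(M;u)\in\Wh(\pi_1(M);u)$ vanish.
\end{enumerate}
\end{theorem}

The new implication is $(3)\Rightarrow(1)$. Its proof provides a substitute for the Whitney trick, which is also available one dimension lower.

\begin{theorem}\label{thm:scob}
Let $(W;\partial_-W,\partial_+W)$ be a smooth $s$-cobordism of dimension $5$. Let $f:W\to[0,1]$ be equal to $0$ on $\partial_-W$, equal to $1$ on $\partial_+W$, and regular along the boundary. Then the graph of $df$ can be moved off the zero section by a Hamiltonian isotopy with compact support in $T^*(\mathrm{int}\,W)$.
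\end{theorem}

\begin{remark}
By Donaldson's work \cite{Do}, there are simply connected $W$ on which every such $f$ has critical points. Eliashberg and Gromov proved that the Whitehead torsion of an $h$-cobordism does force Lagrangian intersections \cite{EG}. By theorem \ref{thm:scob}, the gauge theoretic obstructions do not.
\end{remark}

These two results give a negative answer to Sikorav's problem.

\begin{theorem}\label{thm:examples}
For every $n\geq5$, there is a closed $n$-manifold $M$ that does not fiber over the circle, although the zero section of $T^*M$ can be moved off itself by a symplectic isotopy. For $n=5$, one can take $\pi_1(M)=\Z$.
\end{theorem}

\begin{remark}
In the examples of dimension $n\geq 6$, no homomorphism from $\pi_1(M)$ onto $\Z$ has a finitely presented kernel. Hence no Floer or stable Morse description of the relations can turn the failure of finite presentability into an intersection point. We leave open Sikorav's problem in dimension $4$, and theorem \ref{thm:main} in dimension $5$.
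\end{remark}

The idea is the following. In both situations, a Whitney disc can be made disjoint from one of the two families of spheres involved, but meets the other one, which has codimension $2$. We fit the discs in a hypersurface $N$ invariant under the gradient flow, near which the form reads $\beta+d(x^2)$. A linear symplectic map fixing the zero section turns its graph into the graph of $\beta-d(x^2)$. For this second form, the troublesome spheres have codimension $3$ and the Whitney trick works. Read in the original coordinates, the resulting cancellation is a Hamiltonian isotopy through Lagrangians that need not be graphs.

\medskip

Section 2 sets up the notation and describes the change of sign. Section 3 reviews the cancellation of zeros in cobordisms with handles of two consecutive indices. Section 4 contains the main construction and the proof of theorem \ref{thm:scob}. Theorem \ref{thm:main} is proved in section 5, and the examples are given in section 6.

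\section{Settings}

All manifolds are smooth. The graph of a closed form $\alpha$ is denoted by $\Gamma_\alpha$. A \emph{pseudo-gradient} for a Morse form $\alpha$ is a vector field $X$ with $\alpha(X)>0$ away from the zeros, which is the Euclidean gradient in a Morse chart around each zero. We use the standard operations on handles \cite{Mi,RS}. In particular, an isotopy of a regular level can be realized by changing the pseudo-gradient in a thin slab next to this level \cite[Lemma 4.7]{Mi}.

\subsection{Novikov setting}\label{sec:novikov}

Let $\pi=\pi_1(M)$, and regard $u$ as a homomorphism $\pi\to\R$. The Novikov ring $\Lambda_u$ consists of the sums $\sum n_gg$, with $n_g\in\Z$, that have finitely many nonzero terms in $\{u\geq c\}$ for every $c$. An element is \emph{negative} if it is supported in $\{u<0\}$. A vector or matrix is negative if all its entries are. Let $\Wh(\pi;u)$ be the quotient of $K_1(\Lambda_u)$ by the classes of the units $\pm g$ and $1+a$, with $g\in\pi$ and $a$ negative.

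A finite based free complex over $\Z[\pi]$ is \emph{simply acyclic for $u$} if, after extension of scalars to $\Lambda_u$, it is acyclic and its torsion in $\Wh(\pi;u)$ is zero. Condition (3) of theorem \ref{thm:main} means that the cellular complex of the universal cover $\widetilde M$ is simply acyclic for $u$. We need the following elementary facts.
\begin{enumerate}
\item[(A1)] In a based short exact sequence, if two complexes are simply acyclic, so is the third.
\item[(A2)] If $E$ is a negative square matrix, then $I+E$ is invertible over $\Lambda_u$ and has trivial torsion, by Gaussian elimination.
\item[(A3)] Invertible matrices over $\Lambda_u$ are square, since $\Lambda_u$ maps to the commutative Novikov ring of $u(\pi)$.
\item[(A4)] Turning a handle decomposition upside down replaces its complex by the conjugate transpose, for the involution $g\mapsto\pm g^{-1}$ given by the orientation character. This involution exchanges $\Lambda_u$ and $\Lambda_{-u}$. Hence $(W,\partial_-W)$ is simply acyclic for $u$ if and only if $(W,\partial_+W)$ is simply acyclic for $-u$.
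\end{enumerate}

The flux of $(\phi_t)$ is the class of $\phi_1^*\lambda-\lambda$, where $\lambda$ is the Liouville form. Translating $\phi_t(0_M)$ by suitable closed forms produces an exact Lagrangian isotopy, which extends to a Hamiltonian one. Therefore $u$ is displacing if and only if a compactly supported Hamiltonian isotopy moves $\Gamma_\alpha$ off $0_M$, for one, hence every, closed form $\alpha$ in the class $u$.

\subsection{Displaceable cobordisms}

A closed form on a compact cobordism $W$ is \emph{adapted} if it is positive on some vector field along $\partial W$ that points inward on $\partial_-W$ and outward on $\partial_+W$.

\begin{definition}
Let $u\in H^1(W;\R)$, possibly zero. The pair $(W,u)$ is \emph{displaceable} if, for some adapted form $\alpha$ in the class $u$, a Hamiltonian isotopy with compact support in $T^*(\mathrm{int}\,W)$ moves $\Gamma_\alpha$ off the zero section.
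\end{definition}

Fiberwise multiplication by a nonzero constant conjugates Hamiltonian isotopies to Hamiltonian isotopies. So the property is unchanged if $u$ is multiplied by a positive constant, or if $W$ is turned upside down and $u$ is replaced by $-u$.

\begin{lemma}\label{lem:glue}
Let $W=W_1\cup_YW_2$ be a composition of cobordisms, with $Y$ connected. If $(W_1,u)$ and $(W_2,u)$ are displaceable, so is $(W,u)$.
\end{lemma}

\begin{proof}
Insert $Y\times[0,1]$ between the two pieces, and fix a closed form $\theta$ on $Y$ in the class $u$. In suitable collars $Y\times(-1,0]\subset W_1$ and $Y\times[1,2)\subset W_2$, the two adapted forms are $\theta+dh_1$ and $\theta+dh_2$, with $\partial_th_i>0$. After adding a large constant to $h_2$, we can join $h_1$ to $h_2$ by a function $h$ with $\partial_th>0$. The glued form has no zero in the inserted part, and its class is $u$ because $Y$ is connected. Now apply the two Hamiltonian isotopies, whose supports are disjoint.
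\end{proof}

\subsection{Morse versus Lagrangian settings}

The forms $\beta+d(x^2)$ and $\beta-d(x^2)$ have different Morse theories, but define the same Lagrangian intersection problem. This is the linear algebra behind the classical normal form of clean intersections (see \cite{Po}).

\begin{lemma}\label{lem:flip}
Let $\beta$ be a closed form on a manifold $N$ without boundary. Suppose that $\beta-d(x^2)+dF$ has no zero on $N\times\R$, for some compactly supported function $F$. Then, for $R$ large, a Hamiltonian isotopy with compact support in $T^*(N\times(-R,R))$ moves the graph of $\beta+d(x^2)$ off the zero section.
\end{lemma}

\begin{proof}
Let $\Phi$ be the symplectomorphism of $T^*N\times T^*\R$ that is the identity on the first factor and $(x,\xi)\mapsto(x-\xi,\xi)$ on the second. It fixes the zero section pointwise, and sends the line $\xi=2x$ to the line $\xi=-2x$. Hence
$$
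L_t=\Phi^{-1}\big(\Gamma_{\beta-d(x^2)+t\,dF}\big),\qquad 0\leq t\leq1,
$$
starts at $\Gamma_{\beta+d(x^2)}$ and ends off the zero section. Up to sign, this isotopy is generated by the Hamiltonian $F\circ\mathrm{pr}\circ\Phi$, where $\mathrm{pr}$ is the projection to $N\times\R$. The support of this Hamiltonian meets $\bigcup_tL_t$ in a compact set. Cutting it off outside a neighbourhood of that set does not change the $L_t$.
\end{proof}

\section{Blocks}

\begin{definition}
A \emph{$k$-block} is a compact cobordism $W$ with the following data:
\begin{itemize}
\item a Morse function $f:W\to[-2,2]$, with $f^{-1}(\pm2)=\partial_\pm W$, whose critical points are $q_1,\dots,q_m$, of index $k$ and value $-1$, and $p_1,\dots,p_m$, of index $k+1$ and value $1$;
\item a pseudo-gradient $X$ for which the descending spheres $A_j$ of the $p_j$ and the ascending spheres $B_i$ of the $q_i$ are transverse in $Y=f^{-1}(0)$;
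\item a closed form $\theta$ that vanishes near the critical points;
\item for each $j$, a \emph{principal} point of $A_j\cap B_j$, of weight $0$.
\end{itemize}
Here the \emph{weight} of a point of $A_j\cap B_i$ is the integral of $\theta$ along the orbit from $q_i$ to $p_j$ through this point.
\end{definition}

Put $A=\bigcup A_j$ and $B=\bigcup B_i$. The points of $A\cap B$ that have weight at most $0$ and are not principal are the \emph{excess points}. A block is \emph{reduced} if it has no excess point, and \emph{displaceable} if $(W,[\theta])$ is. Replacing $(f,X,\theta)$ by $(-f,-X,-\theta)$ turns a $k$-block of dimension $n$ into an $(n-k-1)$-block with the same weights, and does not affect displaceability.

We use Morse's cancellation theorem in the following local form \cite{Lau}. Let $p,q$ be critical points of consecutive indices of a function $h$, joined by a single, transverse orbit of a pseudo-gradient. Suppose that all other orbits descending from $p$ reach the level $h(q)-\eta$, where $\eta>0$. Let $\Delta$ be the closure, assumed compact, of the part of the descending manifold of $p$ above this level. Then $p$ and $q$ can be removed, without creating critical points, by changing $h$ in an arbitrarily small neighbourhood of $\Delta$.

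The next lemma allows noncompact manifolds, since it will be applied to $N\times\R$.

\begin{lemma}\label{lem:cancel}
On a manifold $V$ without boundary, let $f$ be a Morse function with critical points $p_j,q_j$ of indices and values as in a block. Let $X$ be a pseudo-gradient, and $\theta$ a closed form vanishing near the critical points. Suppose that
\begin{enumerate}
\item[(a)] the orbits descending from the $p_j$ stay in a compact set as long as $f\geq-3/2$;
\item[(b)] the connecting orbits are transverse, finite in number, and of positive weight, except for one orbit of weight $0$ from $q_j$ to $p_j$ for each $j$;
\item[(c)] $|\theta(X)|\leq C\,df(X)$ for some constant $C$.
\end{enumerate}
Then for all small $\epsilon>0$ there is a compactly supported function $F$ such that $df+\epsilon\theta+dF$ has no zero.
\end{lemma}

\begin{proof}
Take $\epsilon C\leq1/10$, so that $X$ is a pseudo-gradient for $\alpha=df+\epsilon\theta$. The \emph{depth} of a point in the descending manifold of a zero is the integral of $\alpha$ along the orbit from this point up to the zero. A connecting orbit of weight $w$ has total depth $2+\epsilon w$. Choose $0<\eta<1/10$ smaller than $\epsilon w$ for every positive weight $w$.

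In the descending manifold of $p_j$, the points of depth at most $2+\eta$ satisfy $f>-3/2$. By (a), their closure $\Delta_j$ is compact. By (b), every orbit descending from $p_j$ reaches depth $2+\eta$, except the connecting orbit of weight $0$. That orbit is also the only one along which breaking can occur at these depths. So the points added in the closure lie in the descending manifold of $q_j$, and the $\Delta_j$ are pairwise disjoint.

In the universal cover, $\alpha$ has a primitive. The set corresponding to $\Delta_j$ is compact, and lies in the descending manifolds of one lift of $p_j$ and one lift of $q_j$. Hence it projects injectively, and so does a neighbourhood of it. We apply the cancellation theorem in such neighbourhoods, chosen with disjoint projections, and project the modifications to $V$.
\end{proof}

Taking $V=\mathrm{int}\,W$ gives:

\begin{proposition}\label{prop:reduced}
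A reduced block is displaceable.
\end{proposition}

\section{One-sided Whitney discs}

In this section, $W$ is a $2$-block of dimension $n\geq5$. In the $(n-1)$-manifold $Y$, the spheres $A_j$ have dimension $2$, and the spheres $B_i$ have codimension $2$.

By a \emph{Whitney disc} we mean an embedded bigon $D\subset Y$ with one side on $A$ and the other on $B$, which leaves $A$ and $B$ normally along these sides. Its corners are the only points of $A\cap B$ on its boundary. They have opposite signs, for orientations of $Y$ along $D$ and of $A$ and $B$ along the sides. Near a corner, $D$ is the product of its two sides in a local product chart $A\times B$.

When $n=5$, the disc is \emph{framed} if it has a nowhere zero normal field that is tangent to $B$ along the $B$-side, and transverse to $TA+TD$ along the $A$-side.

\begin{definition}
A \emph{one-sided Whitney system} is a family of disjoint Whitney discs whose corners are exactly the excess points, and whose interiors are disjoint from $A$ and transverse to $B$. If $n=5$, the discs are required to be framed.
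\end{definition}

Since the interiors may meet $B$, such a system does not allow the usual Whitney move. Discs of this kind appear in dimension $5$ in the study of corks \cite{Ma}. Our main technical result is:

\begin{proposition}\label{prop:onesided}
A $2$-block of dimension $n\geq5$ that has a one-sided Whitney system is displaceable.
\end{proposition}

\subsection{Preparation lemmas}

In the Morse chart of each critical point, we single out one ascending coordinate and call it $x$.

\begin{lemma}\label{lem:hypersurface}
Suppose $W$ has a one-sided Whitney system. After a change of $X$ that preserves $A$, $B$ and the weights, there is a compact cooriented hypersurface with boundary $N_0\subset Y$ such that
\begin{enumerate}
\item the interior of $N_0$ contains $A$ and all the Whitney discs;
\item $N_0$ meets $B$ transversely, in its interior, along a union $B'$ of $(n-4)$-spheres, one in each $B_i$;
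\item near $A$ and near $B$, $N_0$ is the trace on $Y$ of the orbits issued from the hyperplanes $\{x=0\}$ in the charts of the $p_j$ and of the $q_i$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose a field $\nu$ that will be transverse to $N_0$.

On each disc $D$, take a nowhere zero normal field $\nu$ that is tangent to $B$ along the $B$-side and not in $TA+TD$ along the $A$-side. For $n=5$, this is the framing. For $n\geq6$, choose $\nu$ at the corners tangent to $B$ and not to $D$. Along each side, we then have to extend a nonzero section of a bundle of rank $n-4\geq2$, which is possible. The extension over $D$ exists because its normal bundle has rank $n-3\geq3$.

At an interior point of $D$ on $B$, the space $TB$ is a complement of $TD$, so we can take $\nu$ tangent to $B$. At the points of $A\cap B$ that are not corners, let $\nu$ be any nonzero vector tangent to $B$.

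On $A$, the field $\nu$ is now prescribed along disjoint arcs and points. The normal bundle of $A$ has rank at least $2$. So $\nu$ extends to a nowhere zero normal field on $A$, homotopic to the one induced by $\partial_x$ from the charts of the $p_j$.

On $B_i$, which has dimension at least $2$, the field $\nu$ is also prescribed along disjoint arcs and points. Thicken them to disjoint $(n-4)$-discs in $B_i$ transverse to $\nu$. By the disc theorem, an isotopy of $B_i$ carries the equator $\{x=0\}$ to a sphere $B_i'$ that contains these discs, with $\nu$ always pointing to the same side. Extend $\nu$ along $B'=\bigcup B_i'$ as a field tangent to $B$ and transverse to $B'$.

Let $Z$ be the union of $A$, $B'$ and the Whitney discs. Then $Z\cap B=B'$. Near each point of $Z$, there is a function that vanishes on $Z$ and has positive derivative along $\nu$. At a point of $A\cap B$, take a defining function of $A\times B'$ in the product chart. At any other point, $Z$ has at most two pieces, they meet cleanly, and $\nu$ is not in the sum of their tangent spaces, so a linear function in an adapted chart will do. A partition of unity gives one such function near all of $Z$. Near $Z$, its zero set is a cooriented hypersurface, which meets $B$ transversely and only along $B'$. Let $N_0$ be a small compact neighbourhood of $Z$ in it. This gives (1) and (2).

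The hyperplanes at the $p_j$ trace a germ of hypersurface containing $A$, whose normal field is homotopic to $\nu$. By uniqueness of tubular neighbourhoods, an isotopy of $Y$ fixing $A$ carries this germ to that of $N_0$. The hyperplanes at the $q_i$ trace a germ transverse to $B$ along the equators. In the same way, an isotopy of $Y$ preserving $B$ carries it to the germ of $N_0$ along $B'$. Realize the first isotopy by changing $X$ just above $Y$, and the second by changing $X$ just below $Y$. This gives (3). The descending discs bounded by $A$ and the ascending discs bounded by $B$ are unchanged. Since $\theta$ is exact on each of them, so are the weights.
\end{proof}

Let $N$ be the closure of the union of the orbits through $N_0$. By (3), it coincides with $\{x=0\}$ near each critical point. Thus $N$ is a compact coorientable hypersurface with corners, tangent to $X$ and containing all the critical points. Besides $N\cap\partial W$, it has a \emph{lateral boundary}, made of the orbits through $\partial N_0$. These run from $\partial_-W$ to $\partial_+W$, and the flow is a product near them.

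Let $N'$ be the open manifold obtained from $N$ by removing $\partial W$ and the orbits through a thin closed collar of $\partial N_0$. Put $g=f|_N$.

The Hamiltonian isotopy of lemma \ref{lem:flip} may need a lot of room in the normal direction. The next lemma provides it.

\begin{lemma}\label{lem:room}
Let $\epsilon>0$ be small, $\alpha=df+\epsilon\theta$ and $\beta=\alpha|_N$. For every $R>0$, there are an adapted form $\alpha'$ cohomologous to $\alpha$, whose only zeros are the critical points of $f$, and an open embedding of $N'\times(-R,R)$ in $W$, extending the inclusion of $N'$, on which
$$\alpha'=\beta+d(x^2).$$
\end{lemma}

\begin{proof}
Choose coordinates $(y,x)\in N\times[-\delta,\delta]$ on a tube around $N$, compatible with $\partial W$, with the Morse charts, and with the product structure of the flow along the lateral collar. There is then a function $\rho(y)\geq0$, equal to $1$ on $N'$ and to $0$ near the lateral boundary, such that $X\cdot\rho=0$ on the tube. Since $X$ is tangent to $N$, we have $X\cdot x=ax$ for a smooth function $a$. Since $x$ is an ascending coordinate, $a>0$ at the critical points.

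On the tube, write $\alpha-\beta-d(x^2)=dh$ with $h|_N=0$. The function $h$ vanishes near the critical points. Let $\chi$ be a compactly supported function on $\R$, equal to $1$ near $0$, and set
$$
\alpha_1=\alpha-d\big(\rho(y)\chi(x/\eta)h\big).
$$
The functions $h$, $X\cdot h$ and $X\cdot x$ vanish along $N$. Hence $(\alpha_1-\alpha)(X)=O(\eta)$, and this difference is zero on a fixed neighbourhood of the critical points. For small $\eta$, we get $\alpha_1(X)>0$ away from the critical points. Moreover $\alpha_1=\beta+d(x^2)$ for $y\in N'$ and $|x|$ small.

Next, let $s=e^{Cg(y)}x^2$. Then
$$
X\cdot s=(2a+C\,X\cdot g)\,s.
$$
For $C$ large, the factor in parentheses is positive on $N$, hence on $\{s\leq s_0\}$ for a small $s_0>0$. Choose a nondecreasing function $\sigma$ with $\sigma'=1$ near $0$ and $\sigma=0$ on $[s_0,\infty)$. The function $\psi=\rho(y)\sigma(s)$ extends by zero to $W$, and satisfies $X\cdot\psi\geq0$.

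For every $\mu>0$, the form $\alpha'=\alpha_1+\mu\,d\psi$ is therefore positive on $X$ away from the critical points. In particular it is adapted. On a tube around $N'$ whose width does not depend on $\mu$,
$$
\alpha'=\beta+d\big((1+\mu e^{Cg(y)})x^2\big).
$$
Take $(1+\mu e^{Cg(y)})^{1/2}x$ as the new normal coordinate. For $\mu$ large, its range contains $(-R,R)$ over every point of $N'$.
\end{proof}

\subsection{Proof of proposition \ref{prop:onesided}}

On $N'\times\R$, consider the function and pseudo-gradient
$$
f^\sharp=g(y)-x^2,\qquad X^\sharp=X|_{N'}-2x\,\partial_x,
$$
and the pullback of $\theta|_{N'}$, still denoted by $\theta$. The critical points $q_i$ and $p_j$ now have indices $3$ and $4$. The connecting orbits lie in $N'\times\{0\}$. They are those of the block, with the same weights, because $A\cap B'=A\cap B$.

Let $N_0'=N_0\cap N'$. Projecting $y$ to $N_0'$ along the orbits of $X$ identifies the part $\{|x|<1/2\}$ of the level $\{f^\sharp=0\}$ with $N_0'\times(-1/2,1/2)$. In this part, the descending and ascending spheres are
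$$
A^\sharp=A\times(-1/2,1/2),\qquad B^\sharp=B'\times\{0\}.
$$
Each disc $D$ of the system lies in $N_0'$. Replace it by the graph over $D$ of a small function that vanishes near $\partial D$ and is positive at the finitely many points of $\mathrm{int}\,D\cap B'$. The new discs are embedded and pairwise disjoint. Their interiors miss $B^\sharp$ by construction, and they miss $A^\sharp$ because $\mathrm{int}\,D$ misses $A$. The two corners of each disc still have opposite signs: we have only moved the oriented normal direction of $N_0$ from one family of spheres to the other.

The usual Whitney move can now be performed along these discs. Indeed, for submanifolds of complementary dimensions $r\geq1$ and $3$, the obstruction to framing such a disc lies in the fundamental group of the Stiefel manifold $V_{r-1}(\R^{r+1})$, which is trivial (see the proof of \cite[Theorem 6.6]{Mi}). Here $r=n-4$. We obtain an isotopy of the level, supported near the discs, that removes all the excess points. Realize it by changing $X^\sharp$ on a compact set near the discs, disjoint from the other connecting orbits.

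We check the hypotheses of lemma \ref{lem:cancel} for this new field. Condition (b) has just been arranged. Outside the compact set where the field was changed,
$$
|\theta(X^\sharp)|\leq C\,dg(X)\leq C\,df^\sharp(X^\sharp),
$$
and this compact set contains no critical point, which gives (c). Along an orbit descending from $p_j$, as long as $f^\sharp\geq-3/2$, we have $-3/2\leq g\leq1$ and $x^2\leq5/2$. Moreover $y$ follows the orbits of $X$ outside the compact set where the field was changed, so it stays away from the lateral collar. This gives (a).

For small $\epsilon$, there is thus a compactly supported function $F$ such that
$$
df^\sharp+\epsilon\theta+dF=\beta-d(x^2)+dF
$$
has no zero on $N'\times\R$. Let $R$ be given by lemma \ref{lem:flip}, and then let $\alpha'$ be given by lemma \ref{lem:room}. The Hamiltonian isotopy of lemma \ref{lem:flip} extends by the identity to $T^*W$. It removes all intersections of $\Gamma_{\alpha'}$ with the zero section over $N'\times(-R,R)$, and there are no others. So $(W,\epsilon[\theta])$, and hence $(W,[\theta])$, is displaceable. \qed

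\subsection{Proof of theorem \ref{thm:scob}}

The algebraic part of the proof of the $s$-cobordism theorem holds in dimension $5$ \cite[\S7.1]{FQ}. It gives a decomposition of $W$ with handles of indices $2$ and $3$ only, whose incidence matrix over $\Z[\pi_1(W)]$ is the identity. With $\theta=0$, this is a $2$-block. Its excess points can be grouped in pairs of opposite signs, with disjoint Whitney circles that are null-homotopic in $Y$.

The flow identifies $Y\setminus A$ with the complement of finitely many circles in the $4$-manifold $\partial_+W$. Since $W$ is an $h$-cobordism, it follows that $\pi_1(Y\setminus A)\to\pi_1(Y)$ is an isomorphism. The Whitney circles therefore bound generically immersed discs whose interiors miss $A$.

We improve these discs by two standard operations \cite[\S1.3, \S2.5]{FQ}. Twisting a disc around its $B$-side changes its framing by $\pm1$ and creates one intersection with $B$, so all discs can be made framed. Then each double point, of one disc or between two discs, is removed by pushing one sheet along an arc in the other sheet and off its $B$-side. This preserves the framings and creates two intersections with $B$. Neither operation creates an intersection with $A$. We obtain a one-sided Whitney system, so $(W,0)$ is displaceable by proposition \ref{prop:onesided}.

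Let $dh$ be the resulting adapted form. After rescaling and adding a constant, $h$ takes its values in $(0,1)$. Attach collars to both ends of $W$, and extend $h$ to them without critical points, so that it equals $0$ and $1$ on the new boundary. The enlarged cobordism can be identified with $W$ so that $h=f$ near $\partial W$. Then $\Gamma_{df}$ and $\Gamma_{dh}$ are related by a Hamiltonian isotopy with compact support over the interior, and the theorem follows. \qed

\section{The disjunction criterion}

\subsection{The obstructions}

The next proposition is essentially known (see \cite{Si1,Si3} for the homology, and \cite{EG} for the torsion in the exact case). We include a short proof. It uses the basic theorem on the Novikov complex \cite{Lat,Sch}: on a closed manifold, the Novikov complex of a Morse form in the class $u$ with a transverse pseudo-gradient, based by the zeros, is homotopy equivalent to the cellular complex over $\Lambda_u$ by an equivalence whose torsion in $\Wh(\pi;u)$ is zero.

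\begin{proposition}\label{prop:necessary}
In theorem \ref{thm:main}, the implications $(1)\Rightarrow(2)\Rightarrow(3)$ hold in every dimension.
\end{proposition}

\begin{proof}
A Hamiltonian image of $\Gamma_\alpha$ is the translate by $\alpha$ of a Hamiltonian image of $0_M$. By Sikorav's theorem \cite{Si2}, the latter has a generating function $S$ equal to a nondegenerate quadratic form $Q$ at infinity. The zeros of $\alpha+dS$ correspond to the intersections of the former with $0_M$. This proves $(1)\Rightarrow(2)$.

Assume (2). We may change $\alpha$ in its class, compensating in $S$, and we may add quadratic variables to $S$. In both cases, a slow cutoff far away restores the condition at infinity without creating zeros. So we can assume that $\alpha$ is Morse, and that the index $i$ and coindex $j$ of $Q$ satisfy $i>n+1$ and $j>i+n+1$.

Let $h$ be a Morse function on $S^i\times S^j$ with four critical points, of indices $0,i,j,i+j$, and distinct critical values. Multiply $h$ by a large constant. The Morse chart at the point of index $i$ then contains a ball $U$ such that $S-Q$ is supported in $M\times U$, and such that $h(\overline U)$ contains no other critical value. On $M\times S^i\times S^j$, consider the cohomologous forms
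$$
\omega=\alpha+dh,\qquad\omega'=\omega+d(S-Q).
$$
Let $C$ be a Novikov complex of $\alpha$. For a product pseudo-gradient, the Novikov complex of $\omega$ is the direct sum of four copies of $C$, shifted by $0,i,j$ and $i+j$. The gaps between the degrees exclude any other differential.

The form $\omega'$ has no zero over $U$. Choose a pseudo-gradient for it that agrees with the previous one near the three other critical levels of $h$, and is generic elsewhere. Near these levels, $h$ is monotone along the orbits. So an orbit joining two zeros over the same critical point of $h$ stays over this point. The Novikov complex of $\omega'$ is therefore the previous direct sum with the copy shifted by $i$ removed.

The two complexes are equivalent with zero torsion. Comparing homologies in degrees $i,\dots,i+n$ shows that $C$ is acyclic. Comparing torsions then gives $\tau(C)=0$.
\end{proof}

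For the converse, we cut $M$ into blocks. The handle manipulations follow the pattern of the fibration theorems \cite{Fa,Lat}, but we perform them on a real valued Morse function. For the rest of this section, $n\geq6$ and $M$ is simply acyclic for $u\neq0$.

Choose a lift to $\widetilde M$ of each critical point. An orbit from $g\tilde q$ up to $\tilde p$ is said to have \emph{label} $g$. It contributes $\pm g\tilde q$ to $\partial\tilde p$. We always take for $\theta$ a form in the class $u$ whose primitive on $\widetilde M$ vanishes near the chosen lifts. An orbit with label $g$ then has weight $-u(g)$.

\subsection{Generators}

Start with a handle decomposition that has one $0$-handle and one $n$-handle. Its $1$-handles give generators $t,a_1,\dots,a_m$ of $\pi$. Since $u\neq0$, we may assume $u(t)<0$. Denote by $\tilde t$ and $\tilde a_i$ the corresponding edges of the Cayley graph issued from $1$. The following lemma is Sikorav's argument relating Novikov homology to connectivity in the Cayley graph \cite{Si3}.

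\begin{lemma}\label{lem:words}
For each $i$, there is an edge loop $r_i$ in the Cayley graph that runs once through $\tilde a_i$, and whose other edges of the form $g\tilde a_l$ all satisfy $u(g)<0$.
\end{lemma}

\begin{proof}
The ray $\ell=(1+t+t^2+\cdots)\tilde t$ is a chain over $\Lambda_u$ with boundary $-1$. So $z=\tilde a_i+(a_i-1)\ell$ is a cycle, and hence a boundary. Truncating a chain that it bounds, we find a finite $2$-chain $c$ such that $z-\partial c$ is negative. For $e$ large, the chain
$$
z-\partial c-(a_i-1)t^e\ell
$$
is finite and negative, and its boundary is $a_it^e-t^e$. Its support therefore contains a path from $a_it^e$ to $t^e$. Close this path up with $\tilde a_i$ and two segments of $t$-edges.
\end{proof}

\begin{lemma}\label{lem:ends}
There is a decomposition into successive cobordisms
$$
M=W_0\cup W_1\cup V_2\cup W_{n-2}\cup W_{n-1},
$$
where each $W_k$ is a reduced $k$-block, and $V_2$ has handles of indices $2,\dots,n-2$ only. The complex of $(V_2,\partial_-V_2)$ over $\Z[\pi]$ is simply acyclic for $u$.
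\end{lemma}

\begin{proof}
The $0$-handle and the $1$-handle $t$ form $W_0$. Its two connecting orbits have labels $1$ and $t$, so it is reduced.

In the level above the $1$-handles, choose disjoint embedded circles that cross the ascending spheres according to the words $r_i$, and avoid the attaching circles of the $2$-handles. They persist in the level above the $2$-handles, whose fundamental group is $\pi$. There they are null-homotopic, and hence form a trivial link. As in \cite[Theorem 8.1]{Mi}, we can insert cancelling pairs of indices $2$ and $3$ whose $2$-handles are attached along these circles. Attach the new $2$-handles before the old ones. Together with the $1$-handles $a_i$, they form a $1$-block $W_1$. With the lifts given by the loops $r_i$, it is reduced by lemma \ref{lem:words}.

By (A4), $M$ is also simply acyclic for $-u$. The same construction, performed upside down with $-u$, gives the reduced blocks $W_{n-1}$ and $W_{n-2}$. It only inserts handles of indices $n-2$ and $n-3$, so it does not affect $W_0$ and $W_1$.

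Up to signs, the incidence matrix of a reduced block has the form $I+E$ with $E$ negative. The last assertion follows from (A1) and (A2).
\end{proof}

\subsection{Relations and higher handles}

Let $2\leq k\leq n-3$, and let $Y$ be a level of $M$ that separates the handles of index at most $k$ from those of index at least $k+1$. Then $M$ is obtained from a collar of $Y$ by attaching handles of index at least $3$ on both sides. Hence $Y$ is connected and
\begin{equation}\label{eq:pi}
\pi_1(Y)=\pi.
\end{equation}
In particular, we can slide $(k+1)$-handles over each other with arbitrary coefficients in $\Z[\pi]$.

\begin{lemma}\label{lem:middle}
The cobordism $V_2$ is a composition $W_2\cup\dots\cup W_{n-3}$, where $W_k$ has handles of indices $k$ and $k+1$ only, and its incidence matrix over $\Z[\pi]$ is $I+E$ with $E$ negative. The middle level of each $W_k$ satisfies \eqref{eq:pi}.
\end{lemma}

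\begin{proof}
Suppose that $W_2,\dots,W_{k-1}$ have been split off, and that the remainder $V_k$ has handles of indices $k,\dots,n-2$ and is simply acyclic. Let $C_*$ be its complex over $\Z[\pi]$.

If $k<n-3$, the map $\partial:C_{k+1}\to C_k$ is onto over $\Lambda_u$. By truncation, for each $k$-handle $q_i$ there is a finite chain $c_i\in C_{k+1}$ such that $\partial c_i-\tilde q_i$ is negative. Insert one cancelling pair of indices $k+1$ and $k+2$ for each $i$. Slide its $(k+1)$-handle $p_i$ over the old ones until $\partial\tilde p_i=\partial c_i$, and attach the $p_i$ before the other $(k+1)$-handles. The $q_i$ and the $p_i$ form $W_k$. The remainder $V_{k+1}$ has handles of indices $k+1,\dots,n-2$, and is simply acyclic by (A1) and (A2).

If $k=n-3$, only two indices remain. Let $T$ be the incidence matrix, with rows indexed by the upper handles. It is invertible over $\Lambda_u$, square by (A3), and has zero torsion. After inserting cancelling pairs, there is thus a product $P$ of elementary matrices over $\Lambda_u$ such that $PT$ is diagonal, with entries $\pm g(1+a)$ and $a$ negative. Truncate the entries of the elementary factors at a very low value of $u$. This gives a product $P'$ of elementary matrices over $\Z[\pi]$, with $P'T-PT$ supported as low as we wish. We realize $P'$ by handle slides. After a change of the lifts and orientations of the upper handles, the incidence matrix is $I+E$ with $E$ negative.

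Throughout, the handles of $M$ remain ordered by index, which gives the last assertion.
\end{proof}

\subsection{Proof of theorem \ref{thm:main}}

By proposition \ref{prop:necessary}, only $(3)\Rightarrow(1)$ remains. Lemmas \ref{lem:ends} and \ref{lem:middle} decompose $M$ as $W_0\cup\dots\cup W_{n-1}$. The separating levels are connected, since the handles are ordered by index and there is only one handle of each of the indices $0$ and $n$. By lemma \ref{lem:glue}, it suffices to show that every $(W_k,u)$ is displaceable. For $k=0,1,n-2,n-1$, this is proposition \ref{prop:reduced}.

Let $2\leq k\leq n-3$. Since the incidence matrix is $I+E$, we can choose in each $A_j\cap B_j$ a positive point with label $1$, and declare it principal. This makes $W_k$ a block. Its excess points, whose labels satisfy $u(g)\geq0$, fall into pairs with the same label, on the same spheres, and with opposite signs. Both families of spheres have dimension at least $2$, so these pairs have disjoint Whitney circles. By \eqref{eq:pi}, the circles are null-homotopic in $Y$. Since $\dim Y\geq5$, they bound disjoint embedded Whitney discs, which we take in general position.
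\begin{itemize}
\item If $3\leq k\leq n-4$, both families of spheres have codimension at least $3$ in $Y$, and the interiors of the discs miss them. Whitney moves make the block reduced, and proposition \ref{prop:reduced} applies.
\item If $k=2$, the interiors miss $A$, because $2+2<n-1$. The discs form a one-sided Whitney system, and proposition \ref{prop:onesided} applies.
\item If $k=n-3$, the previous case applies to the block turned upside down.
\end{itemize}
Hence $(M,u)$ is displaceable, that is, $u$ is displacing. \qed

\section{Manifolds that do not fiber}

We now prove theorem \ref{thm:examples}. The manifolds are of known types, going back to Damian \cite{Da1} in high dimension and to Weinberger \cite{We} in dimension $5$. What is new is that their zero sections can be displaced.

\subsection{Dimension at least six}

Let $L$ be a finite flag complex of dimension $2$ that is acyclic over $\Z$ and not simply connected, for instance a suitably triangulated spine of the punctured Poincar\'e sphere. Let $G$ be its right-angled Artin group. It has one generator $s_v$ for each vertex $v$, and two generators commute when their vertices are adjacent. We use the following theorem (\cite{BeBr}, and \cite{MMV,BG} for arbitrary values on the generators): if $\chi:G\to\Z$ is nonzero on every generator, then $\ker\chi$ is finitely presented if and only if $L$ is simply connected.

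The group $G$ is the fundamental group of the Salvetti complex $K$, a union of tori of dimension at most $3$. This complex has one cell $e_\sigma$ for each simplex $\sigma$ of $L$, including the empty one, and over $\Z[G]$,
$$
\partial e_\sigma=\sum_{v\in\sigma}\pm(s_v-1)\,e_{\sigma\setminus v},
$$
with the simplicial signs.

Define $u$ by $u(s_v)=-1$ for all $v$. Then $\partial=\partial_0+E$, where $E$ is negative and $-\partial_0$ is the differential of the augmented chain complex of $L$. Since $L$ is acyclic, an integral change of basis splits each chain group as $P_k\oplus R_k$, so that $\partial_0:R_{k+1}\to P_k$ is the identity matrix. Filter the complex by the subcomplexes $C_{\leq k}\oplus R_{k+1}$. By (A2), all the quotients $R_{k+1}\to P_k$ are simply acyclic, so $K$ is simply acyclic for $u$ by (A1). The involution of $K$ that inverts every generator shows that it is also simply acyclic for $-u$.

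For $n\geq6$, embed $K$ piecewise linearly in $\R^{n+1}$. Let $V$ be a smooth regular neighbourhood, and $M=\partial V$. The codimension of $K$ is at least $4$, so $M$ is connected and $\pi_1(M)=G$. Since $V$ collapses to $K$, it is simply acyclic for $u$ and $-u$. By (A4), the pair $(V,M)$ is simply acyclic for $u$, and by (A1) so is $M$. Theorem \ref{thm:main} shows that $u$ is displacing.

Suppose that $M$ fibers over the circle. The classes of nowhere vanishing closed forms are an open cone, so one of them is a primitive integral class $\chi$ that is nonzero on every generator. Then $\ker\chi$ is the fundamental group of a closed fiber, hence is finitely presented. This contradicts the choice of $L$.

\subsection{Dimension five}

Let $\Sigma$ be a K3 surface. Every isometry between the intersection forms of two closed simply connected smooth $4$-manifolds is induced by a smooth $h$-cobordism \cite{Kr}. Let $W$ be an $h$-cobordism from $\Sigma$ to itself that induces $-\mathrm{Id}$ on $H^2(\Sigma;\Z)$, and let $M$ be obtained by identifying its two ends. Then $M$ is closed and oriented, with $\pi_1(M)=\Z$.

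Since $W$ is simply connected, it is an $s$-cobordism. A function $f$ as in theorem \ref{thm:scob}, compatible with the gluing collars, defines a closed form $df$ on $M$. By that theorem, its graph can be moved off the zero section. So its class is displacing.

Suppose that $M$ fibers over the circle. We may assume that the fiber $\Sigma'$ is connected, so that $\Sigma'\times\R$ is the universal cover of $M$. Thus $\Sigma'$ is a smooth homotopy K3 surface. The monodromy preserves its orientation and acts by $-\mathrm{Id}$ on $H^2$. Since $b_+=3$, it reverses the orientation of a maximal positive subspace of $H^2(\Sigma';\R)$. It also preserves the unique spin$^c$ structure with $c_1=0$. The Seiberg--Witten invariant of this structure is therefore equal to its opposite, and vanishes. But by a theorem of Morgan and Szab\'o \cite{MS}, this invariant is odd on every homotopy K3 surface. So $M$ does not fiber, and the proof of theorem \ref{thm:examples} is complete. \qed

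\end{document}
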